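\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Leb}{\mathcal{L}}

\title[Two-weight inequalities for Riesz potentials]{A sharp two-weight inequality for Riesz potentials:\\ flat measures are extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Riesz potentials acting between two arbitrary measures on $\R^d$ which give no ball more mass than an $n$-plane through its center would. For every real $2\leq \lambda<n$, we prove that the Hardy--Littlewood--Sobolev inequality with kernel $|x-y|^{-\lambda}$ holds for all such measures with Lieb's constant of $\R^n$. This determines the best constant in the Maz'ya--Adams trace inequality for $\dot H^s(\R^d)$, for all integers $n\leq d$ and all $(d-n)/2<s\leq d/2-1$. The only extremal measures are the flat ones. We also obtain the corresponding sharp estimate for the heat kernel, for all $1<p<q<\infty$.
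\end{abstract}

\maketitle

\section{Introduction}

This paper concerns best constants in weighted $L^p\to L^q$ estimates for fractional operators on $\R^d$. We begin with the background. Sawyer \cite{Sa} showed that the fractional maximal operator $\mathcal M^\alpha$ maps $L^p(v)$ to $L^q(u)$, $1<p\leq q<\infty$, as soon as the estimate holds for the functions $v^{1-p'}\chi_Q$, where $Q$ is a cube. Ba\~nuelos and Os\k ekowski \cite{BO} found the optimal constant in the analogous implication on probability spaces with a tree structure, for $\alpha\geq 1/p-1/q$. Their constant comes from Bliss' inequality, the radial form of the sharp Sobolev inequality. They asked for connections of this type in other geometric settings. We give one in Euclidean space itself, for Riesz potentials.

Fix integers $1\leq n\leq d$ and let $\omega_n$ be the volume of the unit ball of $\R^n$. For a Borel measure $\mu$ on $\R^d$, put
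$$ [\mu]=\sup_{x\in\R^d,\ r>0}\frac{\mu(B(x,r))}{\omega_nr^n}.$$
Up to normalization, this is the supremum of the fractional maximal function of $\mu$ of order $d-n$. It is also a testing constant. Indeed, if $v=1$, $d\mu=u\,dx$ and balls replace cubes, then Sawyer's condition says precisely that $[\mu]<\infty$, with $n=q(d/p-\alpha)$. We call $\mu$ \emph{flat} if it is the $n$-dimensional Lebesgue measure on an affine $n$-plane. Flat measures have $[\mu]=1$, but the class $[\mu]\leq 1$ also contains weights, measures on curved surfaces, and fractal measures.

By the trace theorem of D.~R.~Adams \cite{Ad} (see also Maz'ya \cite{Ma}), when $p<q$ the same condition characterizes the boundedness of the Riesz potential $I_\alpha$ from $L^p(\R^d)$ to $L^q(\mu)$. It also governs the Hardy--Littlewood--Sobolev inequality for the operator
$$ T_\lambda(f\mu)(x)=\int_{\R^d}\frac{f(y)}{|x-y|^\lambda}\,d\mu(y),\qquad 0<\lambda<n;$$
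see \cite{GG,KM}. The constants obtained in these works are not optimal. For a single flat measure, on the other hand, the optimal constant is given by a theorem of Lieb \cite{Li}. If $p=2n/(2n-\lambda)$, then
\begin{equation}\label{lieb}
 \iint_{\R^n\times\R^n}\frac{f(x)f(y)}{|x-y|^{\lambda}}\,dx\,dy\leq C_{n,\lambda}\|f\|_{L^p(\R^n)}^2,
\end{equation}
with equality for $f(x)=(1+|x|^2)^{\lambda/2-n}$, where
\begin{equation}\label{defC}
 C_{n,\lambda}=\pi^{\lambda/2}\,\frac{\Gamma((n-\lambda)/2)}{\Gamma(n-\lambda/2)}\left(\frac{\Gamma(n)}{\Gamma(n/2)}\right)^{1-\lambda/n}.
\end{equation}
Our main result says that this constant works for all measures.

\begin{theorem}\label{mainthm}
Let $2\leq\lambda<n$, $p=2n/(2n-\lambda)$ and $q=p'=2n/\lambda$. For any Borel measures $\sigma$, $\mu$ on $\R^d$ with $[\sigma],[\mu]<\infty$, and any $f\in L^p(\sigma)$,
\begin{equation}\label{mainin}
 \|T_\lambda(f\sigma)\|_{L^q(\mu)}\leq C_{n,\lambda}\,[\sigma]^{1/q}[\mu]^{1/q}\,\|f\|_{L^p(\sigma)}.
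\end{equation}
The constant cannot be lowered, even for absolutely continuous measures. If $\sigma=\mu$ and $[\mu]=1$, then equality holds for some $f\neq0$ if and only if $\mu$ is flat.

The estimate \eqref{mainin} also holds, with a sharp constant, when $0<\lambda<\min\{2,n\}$ and $q$ is an integer.
\end{theorem}

By duality we obtain the sharp form of Adams' theorem for $p=2$.

\begin{corollary}\label{cor}
Let $(d-n)/2<s<d/2$ and $q=2n/(d-2s)$. Suppose that $s\leq d/2-1$ or that $q$ is an integer. Then for every $\mu$ with $[\mu]<\infty$ and every $u\in C_c^\infty(\R^d)$,
\begin{equation}\label{trace}
 \|u\|_{L^q(\mu)}^2\leq \frac{\Gamma(d/2-s)}{4^s\pi^{d/2}\Gamma(s)}\,C_{n,d-2s}\,[\mu]^{2/q}\,\|(-\Delta)^{s/2}u\|_{L^2(\R^d)}^2 .
\end{equation}
The constant is optimal.
\end{corollary}

All admissible orders $s$ with $2s$ an integer are covered, because $d-2s=1$ gives $q=2n$. For example, if $d\geq3$, $s=1$ and $n=d-1$, we get
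$$ (d-2)\,|\mathbb S^{d-1}|^{\frac1{d-1}}\left(\int_{\R^d}|u|^{\frac{2(d-1)}{d-2}}d\mu\right)^{\frac{d-2}{d-1}}\leq\int_{\R^d}|\nabla u|^2\,dx\qquad\text{whenever }[\mu]\leq1 .$$
When $\mu$ is flat, this is the sharp trace inequality of Escobar \cite{Es} and Beckner \cite{Be2}. The general flat case of \eqref{trace} is due to Einav and Loss \cite{EL}.

Theorem \ref{mainthm} leaves one case open. We do not know whether \eqref{mainin} holds when $0<\lambda<2$ and $q$ is not an integer. For $n\geq3$ we show that it then holds with an additional factor which is below $1.04$ and is $1+O(n^{-3})$; see Remark \ref{rem}. For the heat kernel, of which Riesz kernels are mixtures, no restriction on the exponents is needed.

\begin{theorem}\label{heatthm}
Let $1<p<q<\infty$ and $w>0$, and write $\alpha=1/p'$, $\beta=1/q$. If $[\sigma],[\mu]<\infty$, then
\begin{equation}\label{heatin}
 \left\|\int e^{-w|\,\cdot\,-x|^2}f(x)\,d\sigma(x)\right\|_{L^q(\mu)}\leq D(\alpha,\beta,w)^{n/2}\,[\sigma]^{\alpha}[\mu]^{\beta}\,\|f\|_{L^p(\sigma)},
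\end{equation}
where
$$ D(\alpha,\beta,w)=\Big(\frac\pi w\Big)^{\alpha+\beta}\,\frac{\alpha^\alpha\beta^\beta(1-\alpha-\beta)^{1-\alpha-\beta}}{(1-\alpha)^{1-\alpha}(1-\beta)^{1-\beta}}.$$
The constant is optimal.
\end{theorem}

Let us describe the method. Symmetrization, on which Lieb's proof rests, is not available for a general measure. We replace it by two arguments.

The first compares $\mu$ with a flat measure when the target exponent is an integer $k$. The norm of a kernel is then the exponential growth rate of certain integrals attached to $k$-regular graphs, and these integrals can be compared one vertex at a time. The link between $L^p\to L^q$ norms and partition functions of random regular graphs is known from Galanis, \v Stefankovi\v c and Vigoda \cite{GSV}. Our Lemma \ref{radius} is a version of it, in a form close to Friedland's formula for the spectral norm of a symmetric tensor \cite{Fr}.

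The second is the second variation argument of Frank and Lieb \cite{FL}, which uses Hersch's centering \cite{He} and goes back to Chang and Yang \cite{CY}. The use of centering in arbitrary codimension is familiar from Li and Yau \cite{LY}. Frank and Lieb conclude with spherical harmonics, which we do not have. Instead, we note that their inequality lowers the exponent of the kernel from $\lambda$ to $\lambda-2$ and leaves $q$ unchanged. The new problem is subcritical, and the resulting room is enough to round $q$ up to an integer. This is how a comparison principle for a discrete set of exponents gives a sharp result on a whole interval.

Section 2 contains the comparison principle. In Section 3 we prove Theorem \ref{mainthm} and Corollary \ref{cor}, including the sharpness and the cases of equality. The short proof of Theorem \ref{heatthm} is in Section 4.

\section{Gaussian integrals, Lieb's inequality and a comparison principle}

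Let $\Leb$ denote Lebesgue measure on $\R^n\subset\R^d$. For a symmetric kernel $K\geq0$, a $\sigma$-finite measure $m$ and an exponent $2\leq q\leq\infty$, set
$$ N_q(K,m)=\sup\left\{\iint K(x,y)f(x)f(y)\,dm(x)\,dm(y)\,:\,f\geq0,\ \|f\|_{L^{q'}(m)}\leq1\right\}.$$
We will use three simple properties of this quantity.

\smallskip

1$^\circ$ If $v>0$, then $N_q(K,vm)=N_q\big(v(x)^{1/q}K(x,y)v(y)^{1/q},m\big)$.

2$^\circ$ If $K_j\uparrow K$, then $N_q(K_j,m)\uparrow N_q(K,m)$.

3$^\circ$ If $m$ has total mass at most $1$ and $q\leq k$, then $N_q(K,m)\leq N_k(K,m)$.

\smallskip

\noindent They follow from the substitution $f\mapsto fv^{1/q'}$, monotone convergence and H\"older's inequality, respectively.

It is convenient to pass to spherical notation. Put
$$ J(x)=1+|x|^2,\qquad \varrho(x,y)=\frac{|x-y|^2}{J(x)J(y)},\qquad d\hat\mu=Z^{-1}J^{-n}\,d\mu,$$
where $Z=\int J^{-n}d\Leb=\pi^{n/2}\Gamma(n/2)/\Gamma(n)$. If $[\mu]\leq1$, then $\hat\mu(\R^d)\leq1$ by the layer cake formula. For $0\leq a<n/2$, let
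$$ A(a)=\frac{\Gamma(n/2-a)\,\Gamma(n)}{\Gamma(n/2)\,\Gamma(n-a)},\qquad\text{so that}\qquad C_{n,2a}=Z^{2a/n}A(a).$$
By 1$^\circ$, for $b>0$ and $2\leq k<\infty$ we have
\begin{equation}\label{transfer}
 N_k(\varrho^{-b},\hat\mu)=Z^{-2/k}N_k\big(|x-y|^{-2b},J^{bk-n}\mu\big).
\end{equation}
In particular, Lieb's theorem reads
\begin{equation}\label{lieb2}
 N_{n/b}(\varrho^{-b},\hat\Leb)=\iint\varrho^{-b}\,d\hat\Leb\,d\hat\Leb=A(b),\qquad 0<b<n/2 .
\end{equation}
The goal of this section is the following statement.

\begin{theorem}\label{integer}
Let $k\geq2$ be an integer and let $0<b<n/2$ satisfy $bk\leq n$. If $[\mu]\leq1$, then $N_k(\varrho^{-b},\hat\mu)\leq A(b)$.
\end{theorem}

The proof rests on two lemmas. The growth condition enters through the first.

\begin{lemma}\label{gauss}
Let $[\mu]\leq1$ and let $S=(S_{ij})$ be a real, symmetric, positive definite $M\times M$ matrix. Then
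$$ \int\exp\Big(-\sum_{i,j}S_{ij}\langle x_i,x_j\rangle\Big)\,d\mu(x_1)\cdots d\mu(x_M)\leq\left(\frac{\pi^M}{\det S}\right)^{n/2},$$
with equality for $\mu=\Leb$.
\end{lemma}

\begin{proof}
For any $z\in\R^d$ and $\tau>0$,
\begin{equation}\label{onegauss}
 \int e^{-\tau|x-z|^2}d\mu(x)=\int_0^\infty\mu(B(z,r))\,2\tau re^{-\tau r^2}dr\leq\Big(\frac\pi\tau\Big)^{n/2}.
\end{equation}
Equality holds if $\mu=\Leb$ and $z\in\R^n$. Now complete the square in $x_M$:
$$ \sum_{i,j}S_{ij}\langle x_i,x_j\rangle=S_{MM}|x_M-z|^2+\sum_{i,j<M}S'_{ij}\langle x_i,x_j\rangle .$$
Here $z$ is a linear combination of $x_1,\ldots,x_{M-1}$. The Schur complement $S'$ is positive definite and $\det S=S_{MM}\det S'$. Integrate in $x_M$ using \eqref{onegauss} and proceed by induction.
\end{proof}

The second lemma expresses $N_k$ through integrals which involve no test functions. Fix an integer $k\geq2$. For $M\geq1$, let $\mathfrak S_{kM}$ be the group of permutations of $\{1,\ldots,kM\}$, and define
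$$ G_M(K,m)=\frac1{(kM)!}\sum_{\xi\in\mathfrak S_{kM}}\int\prod_{e=1}^{kM}K\big(x_{\lceil e/k\rceil},y_{\lceil\xi(e)/k\rceil}\big)\prod_{i=1}^Mdm(x_i)\,dm(y_i).$$
Each $\xi$ encodes a $k$-regular bipartite multigraph, and each edge contributes one factor $K$.

\begin{lemma}\label{radius}
Let $m$ be a finite measure on $\R^d$ and let $K\geq0$ be a bounded, continuous, positive semidefinite kernel. Then
$$ \lim_{M\to\infty}G_M(K,m)^{1/(kM)}=N_k(K,m).$$
\end{lemma}

\begin{proof}
Write $N=N_k(K,m)$. There are a separable real Hilbert space $\mathcal H$ and a bounded continuous map $\phi:\R^d\to\mathcal H$ such that $K(x,y)=\langle\phi(x),\phi(y)\rangle$. Consider the tensor
$$ U=\int\phi(x)^{\otimes k}\,dm(x)\in\mathcal H^{\otimes k}.$$
On any tensor power of $\mathcal H$, let $P$ denote the average over all permutations of the factors. This is the orthogonal projection onto symmetric tensors, so
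\begin{equation}\label{tensor}
 G_M(K,m)=\langle U^{\otimes M},PU^{\otimes M}\rangle=\|PU^{\otimes M}\|^2 .
\end{equation}

\emph{Lower bound.} Take $f\geq0$ with $\|f\|_{L^{k'}(m)}\leq1$ and $F=\int f\phi\,dm\neq0$, and put $h=F/\|F\|$. Since $K\geq0$, the function $\langle h,\phi\rangle$ is nonnegative. H\"older's inequality gives
$$ \|F\|=\int f\,\langle h,\phi\rangle\,dm\leq\left(\int\langle h,\phi\rangle^k\,dm\right)^{1/k}=\langle U,h^{\otimes k}\rangle^{1/k}.$$
As $h^{\otimes kM}$ is a symmetric unit tensor, we get
$$ \|PU^{\otimes M}\|\geq\langle U,h^{\otimes k}\rangle^M\geq\|F\|^{kM}.$$
The supremum of $\|F\|^2$ over $f$ is $N$, so $G_M(K,m)\geq N^{kM}$.

\emph{Upper bound.} By duality, $\|\langle h,\phi\rangle\|_{L^k(m)}^2\leq N\|h\|^2$ for $h\in\mathcal H$. By the triangle inequality in $L^{k/2}(m)$, the same is true in the complexification of $\mathcal H$. Hence
\begin{equation}\label{inj}
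 |\langle U,h^{\otimes k}\rangle|\leq N^{k/2}\qquad\text{for all complex unit vectors }h.
\end{equation}
Given $\delta>0$, choose an orthogonal projection $\Pi$ of finite rank $r\geq 1$ such that $V=\Pi^{\otimes k}U$ satisfies $\|U-V\|\leq\delta$. Identify the complexified range of $\Pi$ with $\mathbb C^r$. Every symmetric tensor $W$ of order $l$ over $\mathbb C^r$ satisfies
$$ \|W\|^2=\binom{l+r-1}{l}\int|\langle W,h^{\otimes l}\rangle|^2\,dh,$$
where $dh$ is the uniform probability measure on the unit sphere of $\mathbb C^r$. This standard identity follows from the orthogonality of monomials on the sphere. We apply it to $W=PV^{\otimes j}$. For $h\in\mathbb C^r$ we have $\langle W,h^{\otimes kj}\rangle=\langle U,h^{\otimes k}\rangle^j$, so \eqref{inj} yields
$$ \|PV^{\otimes j}\|\leq(kj+1)^{r/2}N^{kj/2}.$$
Now expand $U^{\otimes M}=(V+(U-V))^{\otimes M}$ and use $P(W_1\otimes W_2)=P(PW_1\otimes W_2)$. We obtain
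$$ \|PU^{\otimes M}\|\leq\sum_{j=0}^M\binom Mj\|PV^{\otimes j}\|\,\delta^{M-j}\leq(kM+1)^{r/2}\big(N^{k/2}+\delta\big)^M .$$
In view of \eqref{tensor}, it remains to let $M\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integer}]
We use the identity
\begin{equation}\label{gamma}
 t^{-c}=\frac1{\Gamma(c)}\int_0^\infty e^{-wt}w^{c-1}dw,\qquad c,t>0 .
\end{equation}
For $j\geq1$, let
$$ K_j(x,y)=\frac1{\Gamma(b)}\int_0^je^{-w|x-y|^2}w^{b-1}dw,\qquad v_j(x)=e^{-|x|^2/j}J(x)^{bk-n}.$$
Lemma \ref{radius} applies to $K_j$ with either of the finite measures $v_j\mu$ and $v_j\Leb$.

Since $bk\leq n$, formula \eqref{gamma} shows that $v_j$ is a positive mixture of the functions $e^{-\tau|x|^2}$ with $\tau\geq1/j$. So each term of $G_M(K_j,v_j\mu)$ is a positive mixture of integrals as in Lemma \ref{gauss}, in $2M$ variables, and the mixing measure does not depend on $\mu$. Consequently,
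$$ G_M(K_j,v_j\mu)\leq G_M(K_j,v_j\Leb)\qquad\text{for all }M,$$
and Lemma \ref{radius} gives $N_k(K_j,v_j\mu)\leq N_k(K_j,v_j\Leb)$. Let $j\to\infty$, using 1$^\circ$ and 2$^\circ$, and apply \eqref{transfer}. Together with 3$^\circ$ and \eqref{lieb2}, this yields
$$ N_k(\varrho^{-b},\hat\mu)\leq N_k(\varrho^{-b},\hat\Leb)\leq N_{n/b}(\varrho^{-b},\hat\Leb)=A(b),$$
as claimed.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

\subsection{Proof of \eqref{mainin}}
Write $\lambda=2a$, so that $q=n/a$ and $p=n/(n-a)$. By \eqref{gamma}, the kernel $|x-y|^{-2a}$ is an increasing limit of bounded positive semidefinite kernels. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{CS}
 \iint\frac{f(x)g(y)}{|x-y|^{2a}}\,d\sigma\, d\mu\leq\left(\iint\frac{f(x)f(y)}{|x-y|^{2a}}\,d\sigma\, d\sigma\right)^{\frac12}\left(\iint\frac{g(x)g(y)}{|x-y|^{2a}}\,d\mu\, d\mu\right)^{\frac12}
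\end{equation}
for $f,g\geq0$. By duality and homogeneity, \eqref{mainin} reduces to the estimate
\begin{equation}\label{wewant}
 N_q(|x-y|^{-2a},\mu)\leq C_{n,2a}\qquad\text{whenever }[\mu]\leq1 .
\end{equation}
By \eqref{transfer}, this is the same as $N_q(\varrho^{-a},\hat\mu)\leq A(a)$. If $q$ is an integer, it is the case $b=a$, $k=q$ of Theorem \ref{integer}. From now on we assume that $1\leq a<n/2$.

Given $z\in\R^d$ and $t>0$, we may replace $\mu$ by $t^{-n}$ times its image under $x\mapsto(x-z)/t$, and $f$ by $t^{n/p}f(z+t\,\cdot)$. We call this operation a \emph{similarity}. It preserves $[\mu]$, $\|f\|_{L^p(\mu)}$ and the double integral in \eqref{wewant}. We also need the stereographic map
$$ \Phi(x)=\left(\frac{2x}{J(x)},\frac{1-|x|^2}{J(x)}\right)\in\mathbb S^d,\qquad\text{for which}\quad\langle\Phi(x),\Phi(y)\rangle=1-2\varrho(x,y).$$
Here is the form of Hersch's centering lemma that we will use.

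\begin{lemma}\label{center}
Let $\Pro$ be a probability measure on $\R^d$ without atoms. Then there are $z\in\R^d$ and $t>0$ such that $\int\Phi((x-z)/t)\,d\Pro(x)=0$.
\end{lemma}

\begin{proof}
A direct computation shows that
$$ h_{z,t}(x):=\frac{t^2+|x-z|^2}{tJ(x)}=c_0-\langle c,\Phi(x)\rangle,$$
where
$$ c_0=\frac{1+t^2+|z|^2}{2t},\qquad c=\left(\frac zt,\frac{1-t^2-|z|^2}{2t}\right),\qquad c_0^2-|c|^2=1 .$$
Thus $1/(2c_0)\leq h_{z,t}\leq2c_0$, and $H(z,t)=\int\log h_{z,t}\,d\Pro$ is a smooth function.

Since $\Pro$ has no atoms, there is $\delta>0$ such that $\Pro(\langle e,\Phi\rangle>1-\delta)\leq1/3$ for all $e\in\mathbb S^d$. If $\delta|c|\geq1$, the choice $e=c/|c|$ gives
$$ H(z,t)\geq\tfrac23\log(\delta|c|)-\tfrac13\log(2c_0).$$
So $H\to\infty$ as $(z,t)$ leaves the compact subsets of $\R^d\times(0,\infty)$, and $H$ attains its minimum. The equation $\nabla H=0$ at that point is the required identity.
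\end{proof}

The next lemma lowers the exponent of the kernel.

\begin{lemma}\label{descent}
Let $[\mu]\leq1$. Suppose that $N=N_q(|x-y|^{-2a},\mu)$ is positive, finite and attained at $f$. Then, after a similarity, the function $g=fJ^{n-a}$ satisfies
\begin{equation}\label{step}
 \frac1{A(a)}\iint\varrho^{-a}g(x)g(y)\,d\hat\mu\,d\hat\mu\leq\frac1{A(a-1)}\iint\varrho^{1-a}g(x)g(y)\,d\hat\mu\,d\hat\mu .
\end{equation}
\end{lemma}

\begin{proof}
The probability measure $\Pro=f^p\mu$ has no atoms, because $[\mu]<\infty$. By Lemma \ref{center}, after a similarity we have $\int\Phi\,d\Pro=0$. Consider the probability measure
$$ d\mathbb Q(x,y)=N^{-1}|x-y|^{-2a}f(x)f(y)\,d\mu(x)\,d\mu(y).$$
It is a constant multiple of $\varrho^{-a}g(x)g(y)\,d\hat\mu\,d\hat\mu$.

Let $\varphi$ be bounded, with $\int\varphi\,d\Pro=0$. Comparing $f$ with $f(1+\varepsilon\varphi)$ for small $|\varepsilon|$, we get
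\begin{align*}
 \iint(1+\varepsilon\varphi(x))(1+\varepsilon\varphi(y))\,d\mathbb Q&\leq\left(\int(1+\varepsilon\varphi)^p\,d\Pro\right)^{2/p}\\
 &=1+(p-1)\varepsilon^2\int\varphi^2\,d\Pro+o(\varepsilon^2).
\end{align*}
Averaging over the sign of $\varepsilon$ and letting $\varepsilon\to0$ gives
$$ \iint\varphi(x)\varphi(y)\,d\mathbb Q\leq(p-1)\int\varphi^2\,d\Pro .$$
Apply this to each coordinate of $\Phi$ and add the results. We obtain $1-2\iint\varrho\,d\mathbb Q\leq p-1$, that is,
$$ \iint\varrho\,d\mathbb Q\geq\frac{2-p}2=\frac{n/2-a}{n-a}=\frac{A(a-1)}{A(a)} .$$
This is \eqref{step}.
\end{proof}

\begin{proof}[Proof of \eqref{wewant}]
We fix $n$ and argue by induction on $\lfloor a\rfloor$, treating all $d\geq n$ at once.

\emph{Step 1: a subcritical estimate.} We claim that there is $k\in(q,\infty]$, depending only on $n$ and $a$, such that
\begin{equation}\label{sub}
 N_k(\varrho^{1-a},\hat\mu)\leq A(a-1)\qquad\text{whenever }[\mu]\leq1 .
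\end{equation}
If $a=1$, this is trivial with $k=\infty$. If $a\geq2$, it is the induction hypothesis, with $k=n/(a-1)$. Finally, let $1<a<2$. Since $q>2$, we have
$$ \frac n{a-1}-q=\frac q{a-1}>2 .$$
Hence the integer $k=\lfloor q\rfloor+1$ satisfies $q<k\leq n/(a-1)$, and \eqref{sub} is Theorem \ref{integer} with $b=a-1$.

\emph{Step 2: the case when a maximizer exists.} Let $f$ and $g$ be as in Lemma \ref{descent}. By \eqref{step}, \eqref{sub} and H\"older's inequality,
\begin{equation}\label{chain}
 \frac1{A(a)}\iint\varrho^{-a}g(x)g(y)\,d\hat\mu\,d\hat\mu\leq\|g\|_{L^{k'}(\hat\mu)}^2\leq\|g\|_{L^p(\hat\mu)}^2 .
\end{equation}
The left-hand side equals $Z^{-2}N/A(a)$, and the right-hand side equals $Z^{-2/p}$. Thus $N\leq Z^{2/q}A(a)=C_{n,2a}$.

\emph{Step 3: approximation.} By monotone convergence, we may assume that $\mu$ is nonzero and compactly supported. Regarding $\R^d$ as a subspace of a larger Euclidean space does not change $[\mu]$, so we may also assume that $d>2n$. Let $\mu_\varepsilon$ be the convolution of $\mu$ with a standard mollifier. Then $[\mu_\varepsilon]\leq1$, and $\mu_\varepsilon$ has a bounded, compactly supported density.

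Because $2aq=2n<d$, the kernel $|x-y|^{-2a}$ belongs to $L^q(\mu_\varepsilon\otimes\mu_\varepsilon)$. If $f_j\to f$ weakly in $L^p(\mu_\varepsilon)$, then $f_j\otimes f_j\to f\otimes f$ weakly in $L^p(\mu_\varepsilon\otimes\mu_\varepsilon)$. So $N_q(|x-y|^{-2a},\mu_\varepsilon)$ is finite and attained, and Step 2 proves \eqref{wewant} for $\mu_\varepsilon$.

The kernel is lower semicontinuous and $\mu_\varepsilon\to\mu$ weakly. Hence, for continuous $f\geq0$,
$$ \iint\frac{f(x)f(y)}{|x-y|^{2a}}\,d\mu\,d\mu\leq\liminf_{\varepsilon\to0}\iint\frac{f(x)f(y)}{|x-y|^{2a}}\,d\mu_\varepsilon\,d\mu_\varepsilon\leq C_{n,2a}\|f\|_{L^p(\mu)}^2 .$$
Density and Fatou's lemma extend this to all nonnegative $f\in L^p(\mu)$.
\end{proof}

\begin{remark}\label{rem}
Let $n\geq3$, $[\mu]\leq 1$ and $0<a<1$. The quantity $N_{n/a}(|x-y|^{-2a},\mu)$ is the supremum of
$$ \iint\big(F(x)F(y)\big)^{1-a/n}|x-y|^{-2a}\,d\mu\,d\mu$$
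over probability densities $F$, so it is log-convex in $a$. We have proved \eqref{wewant} at the points $a=n/k$ with $k\geq n$ an integer. Consecutive points are at most $1/(n+1)$ apart. Moreover, with $\psi=\Gamma'/\Gamma$, we have
$$ \frac{d^2}{da^2}\log C_{n,2a}=\psi'(n/2-a)-\psi'(n-a)\leq\psi'(n/2-1),\qquad 0<a\leq 1 .$$
Interpolating between consecutive points, we see that \eqref{mainin} holds for all $0<\lambda<2$ with the additional factor
$$ \exp\left(\frac{\psi'(n/2-1)}{8(n+1)^2}\right)\leq e^{\pi^2/256}<1.04 .$$
This factor is $1+O(n^{-3})$ as $n\to\infty$.
\end{remark}

\subsection{Sharpness and the cases of equality}
If $\sigma=\mu$ is flat, then equality in \eqref{mainin} is attained, by \eqref{lieb}. Now restrict $\Leb$ to large balls and mollify it in $\R^d$. The last paragraph of Step 3 shows that any constant valid for these absolutely continuous measures is valid for $\Leb$. So the constant is also sharp for weights.

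Conversely, suppose that $a\geq1$, $\sigma=\mu$, $[\mu]=1$, and that equality holds in \eqref{mainin} for some $f$ with $\|f\|_{L^p(\mu)}=1$. We may assume that $f\geq0$. By \eqref{CS} and \eqref{wewant}, $N_q(|x-y|^{-2a},\mu)$ equals $C_{n,2a}$ and is attained at $f$. After a similarity, both inequalities in \eqref{chain} must therefore be equalities. Since $k'<p$, the second one forces $\hat\mu(\R^d)=1$ and $g$ to be constant $\mu$-almost everywhere. By \eqref{lieb2}, it follows that
$$ \iint J(x)^{a-n}J(y)^{a-n}|x-y|^{-2a}\,d\mu(x)\,d\mu(y)$$
has the same value as for $\Leb$.

Expand the three factors by \eqref{gamma}. The mixing density is strictly positive on $(0,\infty)^3$. Hence Lemma \ref{gauss} is an equality for the form $\tau_1|x|^2+\tau_2|y|^2+w|x-y|^2$ for almost all $\tau_1,\tau_2,w>0$, and then for all of them by continuity. In particular, nothing is lost in the integration in $x$. Put $\tau=\tau_1+w$ and $\theta=w/\tau$. Using continuity once more, we obtain
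\begin{equation}\label{saturated}
 \int e^{-\tau|x-\theta y|^2}d\mu(x)=\Big(\frac\pi\tau\Big)^{n/2}\qquad\text{for }\tau>0,\ \ 0\leq\theta\leq1,\ \ y\in\operatorname{supp}\mu .
\end{equation}
The case $\theta=0$ shows that $d\gamma=\pi^{-n/2}e^{-|x|^2}d\mu$ is a probability measure. Differentiating this case in $\tau$ gives $\int|x|^2d\gamma=n/2$. By \eqref{onegauss} and \eqref{saturated},
$$ \int e^{2\langle x,z\rangle}d\gamma(x)\leq e^{|z|^2}\quad\text{for all }z\in\R^d,\qquad\text{with equality for }z=\theta y .$$
Expand both sides at $z=0$. We find that $\gamma$ has mean zero, that its covariance matrix satisfies $\Sigma\leq\frac12I$, and that $\langle\Sigma y,y\rangle=\frac12|y|^2$ on $\operatorname{supp}\mu$. So $\operatorname{supp}\mu$ lies in the eigenspace of $\Sigma$ for the eigenvalue $1/2$. This eigenspace has dimension at most $n$, because $\operatorname{tr}\Sigma=n/2$.

Thus $\mu$ is carried by an $n$-plane through the origin. The condition $[\mu]=1$ implies that $\mu$ has density at most $1$ with respect to Lebesgue measure on this plane. Since $\gamma$ has mass $1$, the density equals $1$ almost everywhere. Hence $\mu$ is flat, and Theorem \ref{mainthm} is proved.

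\subsection{Proof of Corollary \ref{cor}}
Let $\lambda=d-2s$. The kernel of $(-\Delta)^{-s}$ is $c\,|x-y|^{-\lambda}$, where $c=\Gamma(d/2-s)/(4^s\pi^{d/2}\Gamma(s))$. For $f\geq0$, therefore,
$$ \|(-\Delta)^{-s/2}(f\mu)\|_{L^2(\R^d)}^2=c\iint\frac{f(x)f(y)}{|x-y|^\lambda}\,d\mu\,d\mu .$$
The norm on the left is the supremum of $|\int uf\,d\mu|$ over $u\in C_c^\infty(\R^d)$ with $\|(-\Delta)^{s/2}u\|_2\leq1$. By duality, the best constant $C$ in
$$ \|u\|_{L^q(\mu)}^2\leq C\|(-\Delta)^{s/2}u\|_2^2$$
equals $c\,N_q(|x-y|^{-\lambda},\mu)$. By \eqref{wewant}, this is at most $c\,C_{n,\lambda}[\mu]^{2/q}$, with equality for flat $\mu$. \qed

\section{Proof of Theorem \ref{heatthm}}

Following an idea familiar from Gross' treatment of hypercontractivity \cite{Gr}, we differentiate the norm along a path of exponents. The derivative will be controlled by the second variation at a maximizer.

We may assume that $\sigma$ and $\mu$ are nonzero and compactly supported, with $[\sigma],[\mu]\leq1$. Note that $\alpha+\beta<1$. For $0\leq\theta<1/(\alpha+\beta)$, define
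$$ \Lambda(\theta)=\sup\log\iint F(x)^{1-\theta\alpha}G(y)^{1-\theta\beta}e^{-\theta w|x-y|^2}\,d\sigma(x)\,d\mu(y),$$
where $F$ and $G$ range over the probability densities with respect to $\sigma$ and $\mu$. By H\"older's inequality, $\Lambda$ is finite and convex. Also $\Lambda(0)=0$, and $e^{\Lambda(1)}$ is the norm we want to estimate. Put
$$ \Lambda_0(\theta)=\frac n2\log D(\theta\alpha,\theta\beta,\theta w).$$
We have $\Lambda(0+)\leq0=\Lambda_0(0+)$. So it suffices to prove that the left derivative of $\Lambda$ satisfies $\Lambda_-'\leq\Lambda_0'$ on $(0,1)$.

Fix $\theta\in(0,1)$ and write $\alpha_1=\theta\alpha$, $\alpha_2=\theta\beta$, $W=\theta w$. The kernel is bounded, so by weak compactness the supremum is attained at some pair $(F,G)$. Let $(X,Y)$ have law proportional to the integrand times $\sigma\otimes\mu$. The equality case of H\"older's inequality gives
$$ F(x)^{\alpha_1}=e^{-\Lambda(\theta)}\int G(y)^{1-\alpha_2}e^{-W|x-y|^2}d\mu(y),$$
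and a similar equation holds for $G$. Thus $\log F$ and $\log G$ are essentially bounded, and $X$, $Y$ have laws $F\sigma$, $G\mu$. Varying $\theta$ with $F$ and $G$ fixed, we get
\begin{equation}\label{deriv}
 \theta\Lambda_-'(\theta)\leq\alpha_1h_1+\alpha_2h_2-W\,\E|X-Y|^2,
\end{equation}
where $h_1=-\E\log F(X)$ and $h_2=-\E\log G(Y)$.

Let $V_1=\E|X-\E X|^2$ and $V_2=\E|Y-\E Y|^2$. By Jensen's inequality and \eqref{onegauss}, for any $\tau_1>0$,
\begin{equation}\label{entropy}
 h_1-\tau_1V_1=\E\log\frac{e^{-\tau_1|X-\E X|^2}}{F(X)}\leq\frac n2\log\frac\pi{\tau_1}.
\end{equation}
The same bound holds with the index $2$.

Next, multiply $F^{1-\alpha_1}$ by $1+\varepsilon\varphi_1$ and $G^{1-\alpha_2}$ by $1+\varepsilon\varphi_2$, where $\varphi_1(X)$ and $\varphi_2(Y)$ are bounded and have mean zero. As in Lemma \ref{descent}, maximality implies
$$ 2\,\E\varphi_1(X)\varphi_2(Y)\leq\frac{\alpha_1}{1-\alpha_1}\E\varphi_1(X)^2+\frac{\alpha_2}{1-\alpha_2}\E\varphi_2(Y)^2 .$$
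Take $\varphi_1=(\alpha_2/\alpha_1)^{1/2}(x_j-\E X_j)$ and $\varphi_2=(\alpha_1/\alpha_2)^{1/2}(y_j-\E Y_j)$, and sum over $j=1,\ldots,d$. This gives
\begin{equation}\label{variance}
\begin{split}
 \E|X-Y|^2&\geq V_1+V_2-2\,\E\langle X-\E X,Y-\E Y\rangle\\
 &\geq(1-\alpha_1-\alpha_2)\left(\frac{V_1}{1-\alpha_1}+\frac{V_2}{1-\alpha_2}\right).
\end{split}
\end{equation}
Now choose $\tau_i=W(1-\alpha_1-\alpha_2)/(\alpha_i(1-\alpha_i))$ and insert \eqref{entropy} and \eqref{variance} into \eqref{deriv}. The terms containing $V_1$ and $V_2$ cancel, and we are left with
$$ \theta\Lambda_-'(\theta)\leq\frac n2\sum_{i=1}^2\alpha_i\log\frac{\pi\alpha_i(1-\alpha_i)}{W(1-\alpha_1-\alpha_2)}=\theta\Lambda_0'(\theta).$$
This proves \eqref{heatin}.

For $\sigma=\mu=\Leb$, the estimate is the sharp Young inequality of Beckner \cite{Be1} and Brascamp and Lieb \cite{BL} for convolution with a Gaussian, and equality holds for a suitable Gaussian $f$. Hence the constant is optimal. \qed

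\end{document}
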